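\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\U{\mathcal{U}}
\def\V{\mathcal{V}}
\def\I{\mathcal{I}}
\def\M{\mathcal{M}}
\def\X{\mathcal{X}}
\def\ZZ{\mathcal{Z}}
\def\CC{\mathcal{C}}
\def\BU{\mathrm{BU}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The homotopy type of the moduli stack of singular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Madsen and Weiss computed the stable homology of the moduli stack of smooth complex curves. We determine the homotopy type of the moduli stack of all reduced connected curves, with arbitrary singularities: in every genus $g$ the Hodge bundle identifies it with $\BU(g)$. We also determine, in a stable range, the homotopy types of the closure of $\M_g$ in this stack and of the stack of irreducible curves with a tangent vector.
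\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Madsen and Weiss proved that, in a range of degrees growing with $g$, the moduli stack $\M_g$ of smooth complex curves has the homology of an explicit infinite loop space \cite{MW}, \cite{GMTW}. We solve the corresponding problem for curves with arbitrary singularities. The answer holds in every genus and in all degrees, and it requires neither a group completion nor a plus construction.

A \emph{curve} is a reduced connected projective scheme of dimension one over $\C$, and its \emph{genus} is $\dim H^1(C,\OO_C)$. Flat proper families of curves of genus $g$ form an algebraic stack $\U_g$, locally of finite type \cite[Appendix B]{Sm}. It contains the Deligne--Mumford compactification $\overline\M_g$ as an open substack. It is neither separated nor of finite type, and in general it has components that contain no smooth curve \cite{Mu1}, \cite{Pi}. A stratification of $\U_g$ is described in \cite{BGS}. Bozlee recently proved that $\U_g$ is connected \cite{Bo1}, and that each irreducible component meets the closure of $\M_g$ \cite{Bo2}. To our knowledge no other homotopy group of $\U_g$ has been computed.

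Our starting point is the work of Sadykov \cite{Sa}, who was led by the example of $\overline\M_g$ to cobordism categories of manifolds with prescribed singularities. His results suggest a principle: when enough singular fibers are admitted, moduli spaces that are intractable one by one fit together into a space with a simple homotopy type. His decomposition theorem needs real Morse singularities, which do not occur in algebraic families. Among algebraic singularities nodes have been studied, and they make the answer larger. Eliashberg and Galatius announced a version of the Madsen--Weiss theorem for irreducible nodal curves \cite{ElG}, and Ebert and Giansiracusa found many torsion classes in the homology of $\overline\M_g$ \cite{EbG}. We show that the principle does hold when all singularities are admitted. The simple space comes from $K$-theory instead of a Thom spectrum.

The \emph{Hodge bundle} $\mathbb{E}$ on $\U_g$ is the vector bundle with fiber $H^1(C,\OO_C)^*$. Let $\U_{g,n}$ be the stack of curves with $n$ distinct smooth points. The bundle $\mathbb{E}$ and the cotangent lines at the points have Chern classes $\lambda_1,\dots,\lambda_g$ and $\psi_1,\dots,\psi_n$. We write $|\X|$ for the homotopy type of a stack $\X$ (see section~\ref{s:stacks}).

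\begin{theorem}\label{th:all}
For all $g\ge0$ and $n\ge0$ the Hodge bundle and the cotangent lines define a weak homotopy equivalence
\[
|\U_{g,n}|\longrightarrow \BU(g)\times\BU(1)^n .
\]
In particular $|\U_g|\simeq\BU(g)$, and
\[
H^*(\U_{g,n};\Z)=\Z[\lambda_1,\dots,\lambda_g,\psi_1,\dots,\psi_n].
\]
\end{theorem}

For $n=0$ this is equivalent to the following classification of families.

\begin{corollary}
Two continuous families of curves of genus $g$ over a CW-complex are concordant if and only if their Hodge bundles are isomorphic. Every complex vector bundle of rank $g$ is the Hodge bundle of such a family.
\end{corollary}

Let $\V_g\subset\U_g$ be the closure of $\M_g$, and let $\V_{g,n}$ be its preimage in $\U_{g,n}$. The points of $\V_g$ are the \emph{smoothable} curves. Every modular compactification of $\M_g$ in the sense of Smyth \cite{Sm} is an open substack of $\V_g$. Recall that a map is \emph{$r$-connected} if it is bijective on $\pi_i$ for $i<r$ and surjective on $\pi_r$.

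\begin{theorem}\label{th:sm}
For $g\ge4$ and $n\ge0$ the map $|\V_{g,n}|\to\BU(g)\times\BU(1)^n$ is $(\lfloor2\sqrt g\rfloor-2)$-connected.
\end{theorem}

This determines which characteristic classes survive all degenerations.

\begin{corollary}
A cohomology class on $\M_g$ or $\overline\M_g$ extends to $\U_g$ if and only if it is a polynomial in $\lambda_1,\dots,\lambda_g$. In degrees less than $\lfloor2\sqrt g\rfloor-2$ the same is true for extension to $\V_g$, $g\ge4$.
\end{corollary}

By Mumford's formula \cite{Mu2}, the classes $\lambda_i$ generate the same subring of $H^*(\M_g;\Q)$ as $\kappa_1,\kappa_3,\kappa_5,\dots$. Thus in large genus the odd generators of the stable ring $\Q[\kappa_1,\kappa_2,\dots]$ extend over the closure of $\M_g$, and the even ones do not. Also, $\lambda_1$ and the boundary classes form a basis of the Picard group of $\overline\M_g$ and are independent in cohomology \cite{AC}. So for $g\ge7$ the only line bundles on $\overline\M_g$ that extend to $\V_g$ are the powers of $\det\mathbb{E}$.

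The proofs of the two theorems use curves with very many components. Nevertheless the same stable answer is obtained from irreducible curves. Let $\I_g[1]$ be the stack of irreducible curves of genus $g$ with a nonzero tangent vector at a smooth point. Its open substack of smooth curves has the homotopy type of the moduli space of surfaces with one boundary circle. The next statement is therefore a singular counterpart of both the Harer stability theorem and the Madsen--Weiss theorem.

\begin{theorem}\label{th:irr}
For $g\ge2$ the map $|\I_g[1]|\to\BU(g)$ is $g$-connected.
\end{theorem}

\begin{remark}
The closest precedent for Theorem~\ref{th:all} is in dimension zero. Hoyois, Jelisiejew, Nardin, Totaro and Yakerson \cite{HJNTY} showed that the stack of finite schemes of degree $d$ is $\mathbb{A}^1$-equivalent to $\mathrm{BGL}_{d-1}$, by degenerating every algebra to a square-zero extension. That argument depends on non-reduced schemes, which are not available in $\U_g$.
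\end{remark}

\begin{remark}
We do not know whether the ranges in Theorems~\ref{th:sm} and~\ref{th:irr} are optimal, and we do not prove a version of Theorem~\ref{th:irr} without the marked point.
\end{remark}

We use two known degenerations. One is due to Polishchuk \cite{Po} and applies to curves with sufficiently many marked points. The other is due to Pinkham \cite{Pi} and applies to irreducible curves with one marked point. The main difficulty is that a family of curves need not have any sections, while Polishchuk's degeneration requires disjoint sections that meet every component of every fiber. The new construction that overcomes it is in section~\ref{s:tails}.

\section{Outline}

In section~\ref{s:stacks} we fix notation and describe two operations on curves: attaching a rational tail at an arbitrary point, and absorbing a tail at a smooth point. An absorbed tail leaves behind a marked point. In section~\ref{s:pol} we recall the theorem of Polishchuk, by which the stack of sufficiently marked curves retracts onto a Grassmannian.

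In section~\ref{s:tails} we attach many tails to a given family, let them move independently, and absorb them where marked points are needed. Tails, unlike marked points, can pass through singular points. So each tail ranges over a connected space, and this makes the locus of sufficiently marked curves highly connected relative to the whole parameter space.

\begin{example}
Connectedness of the fibers is not enough to move a single tail to a prescribed place. In the family $xy=t$ the sections $(1,t)$ and $(t,1)$ are not fiberwise homotopic, because over $|t|=1$ their $x$-coordinates have different winding numbers.
\end{example}

In section~\ref{s:main} we reduce the study of any closed substack of $\U_g$ to that of subvarieties of Grassmannians, and prove Theorem~\ref{th:all}. Section~\ref{s:grass} contains a connectivity criterion for such subvarieties. It is applied in section~\ref{s:sm} to prove Theorem~\ref{th:sm} and in section~\ref{s:irr} to prove Theorem~\ref{th:irr}.

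\section{Stacks of singular curves}\label{s:stacks}

\subsection{Markings}
For a family of curves $\pi\colon C\to S$ the equality $\pi_*\OO_C=\OO_S$ holds after every base change. Hence $R^1\pi_*\OO_C$ is locally free of rank $g$ and commutes with base change. Its dual is $\mathbb{E}$.

A \emph{marking} of a curve is a smooth point together with a nonzero tangent vector. Let $\ZZ\subset\U_g$ be an open or closed substack. We write $\ZZ_n$ for its preimage in $\U_{g,n}$, and $\ZZ[n]$ for the stack of curves in $\ZZ$ with $n$ markings at distinct points. Thus $\ZZ[n]\to\ZZ_n$ is a principal $(\C^*)^n$-bundle.

\begin{definition}
A finite set $D$ of smooth points of a curve $C$ is \emph{positive} if it meets every irreducible component and $H^1(C,\OO(D))=0$. We denote by $\ZZ[n]^+\subset\ZZ[n]$ the substack where the set of marked points is positive.
\end{definition}

The first condition says that $\OO(D)$ is ample, so $\ZZ[n]^+$ is open. A set of smooth points containing a positive set is positive. Every curve has a positive set that avoids a given finite set. Indeed, start with one point on each component. If $H^1(\OO(D))\neq0$, then by Serre duality the torsion-free sheaf $\omega_C(-D)$ has a nonzero section. Adding to $D$ a general point where this section does not vanish lowers $\dim H^1(\OO(D))$.

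\subsection{Continuous families}
An algebraic stack $\X$, locally of finite type over $\C$, has an underlying topological stack, presented by the complex points of an atlas. A \emph{continuous family} over a space $K$ is a morphism from $K$ to this topological stack. Locally on $K$ it is the pullback of an algebraic family along a continuous map. Two families are \emph{concordant} if they are the ends of a family over $K\times[0,1]$.

By \cite[Theorem 6.3, Lemmas 5.4 and 5.5]{No} there is a space $|\X|$ carrying a universal family. Every family over a paracompact space $K$ is induced by a map $K\to|\X|$, unique up to homotopy. For our stacks $|\X|$ may be taken paracompact \cite[\S8]{No}. If $\mathcal{Y}\to\X$ is representable, then $|\X|\times_\X\mathcal{Y}$ is a model for $|\mathcal{Y}|$. If $\X$ is an algebraic space, then $|\X|\simeq\X(\C)$.

The singular cohomology of $|\X|$ agrees with the sheaf cohomology of $\X$, and local systems on $|\X|$ correspond to locally constant sheaves on $\X$. Indeed, both sides are computed from the nerve of an atlas, whose terms are complex analytic spaces. Cohomology classes and local systems can therefore be pulled back along any continuous family. For compact spaces other than polyhedra, cohomology will mean sheaf cohomology.

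\subsection{Tails}\label{ss:tails}
Let $C\to S$ be a family of marked curves and $x$ a section disjoint from the markings. It may pass through singular points. To \emph{attach a tail} at $x$ is to form the pushout of $C$ and $\PP^1\times S$ along $x$ and the zero section. The structure sheaf of the result is an extension of $\OO_C$ by $\OO_{\PP^1}(-1)$. So we obtain a flat family of curves of the same genus, compatibly with base change. If $y$ is the coordinate on the tail, we mark the point $y=\infty$ by the tangent vector dual to $d(1/y)$. Tails can be attached at several sections of $C$, which are allowed to meet each other. The result does not depend on the order.

Now suppose that $x$ lies in the smooth locus and is disjoint from the markings and from the other attaching sections. Let $w$ be a vertical tangent vector field along $x$, which may vanish. Working locally on $S$, choose a fiberwise coordinate $z$ on a neighborhood $U$ of $x$ that vanishes exactly on $x$, and replace $U$ by
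\[
\{\,zy=dz(w)\,\}\subset U\times\PP^1 .
\]
This is a flat family, which we mark at $y=\infty$ as before. A change of coordinate $z'=hz$ is compensated by $y'=y\,h(x)/h$, so the construction is canonical. Where $w=0$ it is the attachment of a tail. Where $w\ne0$ it returns the curve $C$ itself, with the new marking $(x,w)$. In this case we say that the tail is \emph{absorbed}.

\begin{lemma}\label{l:closed}
Every closed substack of $\U_g$ is preserved by attaching tails.
\end{lemma}

\begin{proof}
The curve $C$ with a tail at a smooth point is the fiber at $w=0$ of a family whose other fibers are isomorphic to $C$. The curves with a tail at an arbitrary point form a family over $C$, and smooth points are dense in $C$.
\end{proof}

\section{The Polishchuk theorem}\label{s:pol}

Let $G_m$ be the Grassmannian of subspaces $W\subset\C^m$ of codimension $g$. The map $G_m\to\BU(g)$ classifying the bundle $(\C^m/W)^*$ is $(2m-2g+1)$-connected. Regard $\C^m$ as a product of $m$ fields, and consider the subalgebra
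\[
\C\oplus Wx\oplus\C^mx^2\oplus\C^mx^3\oplus\cdots\ \subset\ \C^m[x].
\]
Its spectrum has $m$ branches through one point. Completing each branch by a marked point at infinity, we obtain a curve $C_W$ of genus $g$, which we call a \emph{star}.

Conversely, let $C$ be a curve with $m$ markings forming a positive set $D$. The tangent vectors identify $H^0(\OO(D)/\OO)$ with $\C^m$. The polar parts of the functions in $H^0(\OO(D))$ form a subspace $W(C)\subset\C^m$, and $\C^m/W(C)=H^1(C,\OO)$.

\begin{theorem}[Polishchuk, {\cite[Theorem 1.2.2]{Po}}]\label{th:pol}
Let $m\ge\max(g,2)$. Then $\U_g[m]^+$ is a scheme, and $C\mapsto W(C)$ is an affine morphism of finite type to $G_m$. The action of $\C^*$ that rescales all tangent vectors simultaneously has non-negative weights on the coordinate rings over the standard charts of $G_m$. Its fixed locus is the image of the section $W\mapsto C_W$.
\end{theorem}

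The action therefore extends to $0\in\C$, and contracts $\U_g[m]^+$ onto $G_m$. For a closed substack $\ZZ\subset\U_g$ we put
\[
G_m(\ZZ)=\{\,W\in G_m\mid C_W\in\ZZ\,\}.
\]
This closed subvariety is invariant under scalings and permutations of the coordinates. The subscheme $\ZZ[m]^+$ is closed and $\C^*$-invariant in $\U_g[m]^+$, so the contraction preserves it.

\begin{corollary}\label{c:pol}
If $C\in\ZZ[m]^+$, then $W(C)\in G_m(\ZZ)$. The resulting map $\ZZ[m]^+\to G_m(\ZZ)$ is a homotopy equivalence, compatible with the maps to $\BU(g)$.
\end{corollary}

\section{Spaces of tails}\label{s:tails}

\begin{theorem}\label{th:tails}
Let $\ZZ\subset\U_g$ be a closed substack, and let $n,N\ge1$. Let $\xi\colon K\to\ZZ[n]$ be a continuous family over a non-empty finite polyhedron. Then there are an integer $m\ge N$, a compact metrizable space $P$, a closed subspace $P'\subset P$, a family $\eta\colon P\to\ZZ[n+m]$ and a map $\sigma\colon K\to P$ such that
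\begin{itemize}
\item[(a)] $\eta$ takes $P'$ into $\ZZ[n+m]^+$;
\item[(b)] every point of $P$ is joined to $P'$ by a path, and $H^i(P,P';L)=0$ for all $i<N$ and all locally constant sheaves $L$ on $P$;
\item[(c)] after the last $m$ markings are forgotten, $\eta\circ\sigma$ is concordant to $\xi$.
\end{itemize}
\end{theorem}

Theorem~\ref{th:tails} is proved in subsection~\ref{ss:proof}. We first reserve, for each tail, a place where it can be absorbed without meeting the other tails.

\subsection{Disjoint tubes}
Let $\CC\to K$ be the total space of $\xi$, with fibers $C_s$ and marked sections $p_1,\dots,p_n$. It is compact and metrizable, and we fix a metric on it. Let $\Delta\subset\C$ be the closed unit disc. A \emph{tube} over a compact set $A\subset K$ is an embedding of $A\times\Delta$ into the smooth locus of $\CC|_A$ that extends, over a slightly larger open disc, to a fiberwise holomorphic open embedding over $A$. Its \emph{core} is the section $A\times\{0\}$. Every smooth point of a fiber $C_s$ lies on the core of a tube over a compact neighborhood of $s$.

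\begin{lemma}\label{l:tubes}
There are a finite set $E$, open sets $O_e,O'_e\subset K$ for $e\in E$ with $\overline{O_e}\subset O'_e$, and pairwise disjoint tubes of two kinds:
\begin{itemize}
\item a tube over $K$ with core $p_i$, for each $i=1,\dots,n$;
\item a tube over $\overline{O'_e}$, with core denoted by $q_j$, for each $j=(e,\nu)$ in $J=E\times\{1,\dots,N\}$.
\end{itemize}
They can be chosen so that, for every $s\in K$ and every choice of indices $\nu(e)$, the set $\{\,q_{(e,\nu(e))}(s)\mid s\in O_e\,\}$ is positive in $C_s$.
\end{lemma}

\begin{proof}
Positivity is an open condition. Hence there are finitely many compact sets $K_\alpha$ whose interiors cover $K$, and over each $K_\alpha$ finitely many disjoint tubes avoiding the $p_i$, with the following property: in every fiber, any choice of one point from each of these tubes is a positive set. Call these the \emph{initial} tubes, and let $\ell$ bound their number for a single $\alpha$. Initial tubes for different $\alpha$ may intersect.

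Embed $K$ in some $\R^d$. Fix more than $7^d\ell N$ points in the interior of $\Delta$. They give the same number of disjoint \emph{horizontal} sections in each initial tube. Choose $\varepsilon>0$ so that the images of two horizontal sections in the same tube are at distance at least $\varepsilon$.

For $\beta\in\delta\Z^d$ let $O_\beta$ and $O'_\beta$ be the intersections of $K$ with the open cubes of sides $2\delta$ and $3\delta$ centered at $\beta$. We keep only those $\beta$ for which $O_\beta$ is non-empty. The sets $O_\beta$ cover $K$, and each $\overline{O'_\beta}$ meets at most $7^d$ sets of the same kind. Choose $\delta$ so small that each $\overline{O'_\beta}$ lies in some $K_{\alpha(\beta)}$, and each horizontal section over $K_{\alpha(\beta)}$ maps it to a set of diameter less than $\varepsilon$. Let $E$ be the set of pairs $e$ consisting of an index $\beta$ and an initial tube over $K_{\alpha(\beta)}$. Put $O_e=O_\beta$ and $O'_e=O'_\beta$.

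We choose the sections $q_j$ one at a time. For $j=(e,\nu)$ the candidates are the restrictions to $\overline{O'_e}$ of the horizontal sections in the tube of $e$. At most $7^d\ell N$ of the sections already chosen have a domain that meets $\overline{O'_e}$. Each has diameter less than $\varepsilon$, and so meets at most one candidate. Therefore some candidate is disjoint from all sections already chosen. The positivity statement follows by taking, for a given $s$, an index $\beta$ with $s\in O_\beta$.

It remains to thicken the sections. The $q_j$ lie in initial tubes. Near $p_i$ choose, locally on $K$, fiberwise holomorphic coordinates that vanish on $p_i$ and have derivative $1$ along the marked tangent vector. A partition of unity on $K$ combines them into one such coordinate over all of $K$. The sections are finitely many disjoint compact sets, so sufficiently thin tubes around them are disjoint.
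\end{proof}

\subsection{Proof of Theorem~\ref{th:tails}}\label{ss:proof}
We put $m=|J|$ and use one tail for each $j\in J$.

\emph{The space $P$.} For $j=(e,\nu)$ let $\Theta_j$ be the part $O'_e\times\operatorname{int}\Delta$ of the tube around $q_j$. It is open in $\CC$. Remove from $\CC$ the open tubes around $p_1,\dots,p_n$ and all the sets $\Theta_i$ with $i\neq j$. To the remaining compact space glue the cylinder $\overline{O_e}\times[0,1]$, identifying $(s,0)$ with $q_j(s)$. Call the result $Y_j$.

The fiber of $Y_j$ over $s$ is obtained from $C_s$ by removing from the smooth locus finitely many open discs with disjoint closures, and possibly attaching an interval. It is therefore a \emph{connected} finite polyhedron. A point of $Y_j$ determines a point $x_j\in C_s$ and a tangent vector $w_j$ at $x_j$. Off the cylinder $x_j$ is the point itself and $w_j=0$. At the point $(s,t)$ of the cylinder $x_j=q_j(s)$ and $w_j=t\,\partial/\partial z$, where $z$ is the coordinate of the tube. We call $(s,1)$ the \emph{tip} of the fiber.

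Let $P$ be the fiber product of all the $Y_j$ over $K$.

\emph{The family $\eta$.} To a point of $P$ over $s$ we assign the curve $C_s$ with tails at all the $x_j$, where the $j$-th tail is absorbed with vector $w_j$ if $w_j\neq0$. To see that this is a continuous family, fix a point of $P$. If $x_j\in\Theta_j$, then at all nearby points $x_j$ is smooth and distinct from the markings and from the other $x_i$. So the second construction of subsection~\ref{ss:tails} applies. If $x_j\notin\Theta_j$, then $w_j=0$ at all nearby points, and the first construction applies. Thus near each point the family is pulled back from an algebraic one. These local descriptions agree canonically on overlaps. The curves lie in $\ZZ$ by Lemma~\ref{l:closed}.

\emph{The subspace $P'$.} A point of $P$ over $s$ belongs to $P'$ if, for every $e$ with $s\in O_e$, at least one of its $N$ coordinates indexed by $(e,1),\dots,(e,N)$ is the tip. Since the sets $O_e$ are open, $P'$ is closed.

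\emph{Proof of (a).} At a point of $P'$ the curve consists of $C_s$ and the unabsorbed tails. Let $D$ be its set of marked points. By Lemma~\ref{l:tubes}, the set $D\cap C_s$ is positive in $C_s$. Each tail carries one point of $D$. The restriction from $\OO(D)$ to $\OO_{C_s}(D)$ is surjective, and its kernel is a sum of sheaves $\OO_{\PP^1}$, one for each tail. Hence $H^1(\OO(D))=0$, and $D$ is positive.

\emph{Proof of (b).} The fiber $P_s$ is a product of connected polyhedra and $P'_s$ is non-empty. This gives the statement about paths.

For the second statement we use the fat wedge estimate familiar from Lusternik--Schnirelmann theory. In each factor of $P_s$ collapse a maximal tree, taking the tip, if there is one, as a vertex. This does not change the homotopy type of the pair $(P_s,P'_s)$, and now each factor has a single $0$-cell. A product cell lies outside $P'_s$ only if, for some $e$, all of its $N$ factors indexed by $e$ have positive dimension. So the relative cells have dimension at least $N$, and $H^i(P_s,P'_s;L)=0$ for $i<N$.

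Let $f\colon P\to K$ be the projection, and let $L'$ be the extension by zero of $L|_{P\setminus P'}$. Since $f$ is proper, the stalk of $R^if_*L'$ at $s$ is $H^i(P_s,P'_s;L)$. The Leray spectral sequence now gives $H^i(P,P';L)=H^i(P;L')=0$ for $i<N$.

\emph{Proof of (c).} Here we use $n\ge1$. Choose $m$ distinct points on $\partial\Delta$. They define disjoint sections $b_j$ on the boundary of the tube around $p_1$, and $b_j$ takes values in $Y_j$. Put $\sigma(s)=(b_j(s))_{j\in J}$. Then $\eta\circ\sigma$ is the family $\xi$ with tails at the $b_j$. Absorbing them with the vectors $t\,\partial/\partial z$, $t\in[0,1]$, gives the required concordance. \qed

\section{Homotopy types of stacks of singular curves}\label{s:main}

\begin{theorem}\label{th:red}
Let $\ZZ\subset\U_g$ be a closed substack and let $r\ge2$. Suppose that $G_m(\ZZ)\to\BU(g)$ is $r$-connected for all large $m$. Then $|\ZZ_n|\to\BU(g)\times\BU(1)^n$ is $r$-connected for all $n\ge0$.
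\end{theorem}

The space $|\ZZ[n]|$ is the homotopy fiber of $|\ZZ_n|\to\BU(1)^n$. So it suffices to prove that $|\ZZ[n]|\to\BU(g)$ is $r$-connected.

\subsection{The case $n\ge1$}
Put $X=|\ZZ[n]|$. By Corollary~\ref{c:pol}, for large $m$ the composition
\begin{equation}\label{eq:comp}
\ZZ[n+m]^+\longrightarrow X\longrightarrow\BU(g)
\end{equation}
is $r$-connected. In particular $\ZZ[n+m]^+$ is simply connected, and $H_k(X)\to H_k(\BU(g))$ is surjective for $k\le r$.

Let $a\in H_k(X;\Z)$. It comes from a finite polyhedron $K$ by means of a family $\xi$. Apply Theorem~\ref{th:tails} with $N>k$ so large that \eqref{eq:comp} is $r$-connected for all $m\ge N$. We claim that $a$ comes from $\ZZ[n+m]^+$.

If it does not, there is a class
\[
c\in H^k(X;\Q/\Z)=\operatorname{Hom}(H_k(X),\Q/\Z)
\]
that pulls back to zero on $\ZZ[n+m]^+$ and satisfies $c(a)\ne0$. By (a) the pullback of $c$ to $P$ vanishes on $P'$. By (b) it vanishes on $P$. By (c) we get $\xi^*c=0$, which contradicts $c(a)\neq0$. This proves the claim. It follows that $H_k(X)\to H_k(\BU(g))$ is injective for $k<r$. In particular $X$ is connected.

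Next let $L$ be a local system on $X$ with stalk $A$, and let $\xi$ be a family over the circle. Apply Theorem~\ref{th:tails} with $N\ge2$ large. The pullback of $L$ to $\ZZ[n+m]^+$ is constant. By (a) and (b) this gives a homomorphism
\[
A\longrightarrow H^0(P';L)\cong H^0(P;L).
\]
The induced map from $A$ to the stalk of $L$ is bijective at the points of $P'$. By transport along paths it is bijective at all points of $P$. So $L$ is constant on $P$, and by (c) it is constant on the circle. Taking for $L$ the regular representation of $\pi_1X$, we see that $X$ is simply connected. By the Whitehead theorem, $X\to\BU(g)$ is $r$-connected.

\subsection{The case $n=0$}
We use the following criterion of Galatius and Randal-Williams \cite[Theorem 6.2]{GRW}. Let $X_\bullet\to X_{-1}$ be an augmented semi-simplicial space. Suppose that $X_p$ is an open subspace of the $(p+1)$-fold fiber product of $X_0$ over $X_{-1}$, and consists of the tuples all of whose pairs lie in $X_1$. Suppose also that
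\begin{itemize}
\item $X_0\to X_{-1}$ is surjective, and maps from discs to $X_{-1}$ lift locally through any prescribed point of $X_0$;
\item for any $v_1,\dots,v_k$ in one fiber there is a point $v$ in that fiber with $(v_i,v)\in X_1$ for all $i$.
\end{itemize}
Then the realization of $X_\bullet$ maps to $X_{-1}$ by a weak homotopy equivalence.

Take $X_{-1}=|\ZZ|$, and let $X_p$ be the space of $p+1$ markings at distinct points of a fiber of the universal curve. The first condition holds because $\ZZ[1]\to\ZZ$ is smooth and surjective. The second holds because a curve has infinitely many smooth points. The space $X_p$ is a model for $|\ZZ[p+1]|$, so each composition $X_p\to|\ZZ|\to\BU(g)$ is $r$-connected. These compositions form a map from $X_\bullet$ to the constant semi-simplicial space $\BU(g)$. Realization preserves $r$-connected maps, and so $|\ZZ|\to\BU(g)$ is $r$-connected. This proves Theorem~\ref{th:red}. \qed

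\subsection{Proof of Theorem~\ref{th:all}}
For $\ZZ=\U_g$ we have $G_m(\ZZ)=G_m$. The connectivity of $G_m\to\BU(g)$ tends to infinity with $m$, so Theorem~\ref{th:red} applies for every $r$. \qed

\section{Subvarieties of Grassmannians}\label{s:grass}

Every $W\in G_m$ is the row space of a unique matrix in reduced echelon form. The \emph{pivot} of a row is the position of its first nonzero entry. The subspaces with given pivots form a \emph{Schubert cell} $\Omega$. It is an affine space, whose coordinates are the \emph{free entries} $a_{ij}$. Here $i$ is a pivot and $j>i$ is one of the $g$ positions that are not pivots.

\begin{lemma}\label{l:cells}
Let $T\subset G_m$ be a closed subvariety and let $r\ge1$. Suppose that $T$ contains all Schubert cells of real dimension at most $r$. Suppose that for every other cell $\Omega$ and every local system $L$ on $T$,
\[
H^i_c(T\cap\Omega;L)=0\qquad\text{for }i\le r.
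\]
Then the inclusion $T\to G_m$ is $r$-connected.
\end{lemma}

\begin{proof}
Let $G'$ be the union of the cells of real dimension at most $r$. It is closed and simply connected, and the pair $(G_m,G')$ is $r$-connected. Adding the sets $T\cap\Omega$ in order of the dimension of $\Omega$, we find
\[
H^i(T,G';L)=H^i_c(T\setminus G';L)=0\qquad\text{for }i\le r.
\]
In particular $H^0(T;L)=H^0(G';L)$ for all $L$, so $T$ is connected and simply connected. Taking $L=\Q/\Z$ gives $H_i(T,G')=0$ for $i\le r$. By the Hurewicz theorem $(T,G')$ is $r$-connected, and the lemma follows.
\end{proof}

\section{Smoothable curves}\label{s:sm}

A general star with many branches need not be smoothable \cite{Pi}. We show that stars with sparse matrices are smoothable, and that the remaining stars do not affect the topology in low degrees. Throughout this section $m>g$.

\begin{lemma}\label{l:sparse}
If at most $g$ of the free entries of $W\in G_m$ are nonzero, then $C_W$ is smoothable.
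\end{lemma}

\begin{proof}
Put $k=m-g$. After a permutation of the coordinates, $W$ is the row space of a matrix with columns $e_1,\dots,e_k,u_1,\dots,u_g$, where the $e_i$ are the standard basis of $\C^k$. The vectors $u_j$ have at most $g$ nonzero entries in total.

We construct a marked curve $C$ together with a map $\varphi$ from the complement of its marked points to $\C^k$. Begin with the union of the coordinate axes in $\C^k$, each completed by a marked point at infinity. This curve has genus $0$, its marked set is positive, and it is smoothable by Lemma~\ref{l:closed}.

To \emph{join} two distinct unmarked points $x,x'$ means to glue to them the points $0$ and $1$ of a new line $\PP^1$ with coordinate $y$. We mark $y=\infty$, and extend $\varphi$ to the line by $\varphi(x)+y(\varphi(x')-\varphi(x))$. We call $\varphi(x')-\varphi(x)$ the \emph{direction} of the line. A join raises the genus by one. It preserves positivity, because the kernel of the restriction of $\OO(D)$ to the old curve is $\OO_{\PP^1}(-1)$. It also preserves smoothability. Indeed, if $x$ and $x'$ are smooth points, they extend to sections of a smoothing of the old curve, and joining these sections deforms the new curve to nodal curves. Arbitrary pairs $x,x'$ are limits of pairs of smooth points.

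Let $u=c_1e_{i_1}+\dots+c_se_{i_s}$ have exactly $s\ge1$ nonzero entries. A line with direction $u/s$ can be produced by $s$ joins, as follows. Let $x_1$ be the point $c_1e_{i_1}$ on its axis. For $l=2,\dots,s$ join $x_{l-1}$ to the point $c_le_{i_l}$ on its axis, and let $x_l$ be the point $y=1/l$ of the new line. Then $\varphi(x_l)=(c_1e_{i_1}+\dots+c_le_{i_l})/l$. Finally join the origin to $x_s$.

Do this for each nonzero $u_j$, and add arbitrary joins until there are $g$ in all. We obtain a curve $C\in\V_g[m]^+$. The $k$ components of $\varphi$ have at most simple poles at the marked points. Their polar parts are the rows of a matrix whose columns are $e_1,\dots,e_k$ and the $g$ directions. This matrix has rank $k$, so its row space is $W(C)$. By Corollary~\ref{c:pol}, $W(C)\in G_m(\V_g)$.

The variety $G_m(\V_g)$ is closed and invariant under scalings and permutations. We may therefore rescale each column $u_j/s$ to $u_j$, let the directions of the auxiliary lines tend to zero, and reorder the columns. The result is $W$.
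\end{proof}

\subsection*{Proof of Theorem~\ref{th:sm}}
Put $r=\lfloor2\sqrt g\rfloor-2\ge2$ and $T=G_m(\V_g)$. By Theorem~\ref{th:red} it suffices to check the hypotheses of Lemma~\ref{l:cells}. By Lemma~\ref{l:sparse}, $T$ contains all cells of complex dimension at most $g$, and hence all cells of real dimension at most $r$.

Let $\Omega$ be a cell of real dimension greater than $r$. The torus $(\C^*)^m$ acts on $\Omega$ by multiplying $a_{ij}$ by $t_j/t_i$. The subgroup $t_j=t^j$ contracts $T\cap\Omega$ to the origin, so every local system on $T\cap\Omega$ is constant. We therefore use constant coefficients.

Partition $\Omega\setminus T$ according to the set $\Sigma$ of pairs $(i,j)$ with $a_{ij}\ne0$. By Lemma~\ref{l:sparse} only sets with $|\Sigma|>g$ occur. Regard $\Sigma$ as the edge set of a bipartite graph, and let $\rho$ be the number of edges in a maximal forest. A connected bipartite graph with $\rho'+1$ vertices has at most $(\rho'+1)^2/4$ edges. Moreover
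\[
(\rho'+1)^2+(\rho''+1)^2\le(\rho'+\rho''+1)^2\qquad\text{for }\rho',\rho''\ge1 .
\]
Hence $g<|\Sigma|\le(\rho+1)^2/4$, which gives $\rho\ge r+2$.

The characters $t_j/t_i$ of the edges of the forest define a split surjection $(\C^*)^m\to(\C^*)^\rho$. Using a splitting to normalize the corresponding entries to $1$, we write the part of $\Omega\setminus T$ indexed by $\Sigma$ as a product $(\C^*)^\rho\times Y$. This space has a factor $\R^\rho$, so its compactly supported cohomology vanishes in degrees less than $\rho$. Adding the parts in order of $|\Sigma|$, we get $H^i_c(\Omega\setminus T)=0$ for $i\le r+1$. The exact sequence
\[
H^i_c(\Omega)\longrightarrow H^i_c(T\cap\Omega)\longrightarrow H^{i+1}_c(\Omega\setminus T)
\]
now shows that $H^i_c(T\cap\Omega)=0$ for $i\le r$. \qed

\section{Irreducible curves}\label{s:irr}

Irreducible curves form an open substack $\I_g\subset\U_g$. It is not preserved by attaching tails, so a different argument is needed. We assume $g\ge2$.

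Let $T_g$ be the set of unital subalgebras $A\subset\C[u]$ of codimension $g$ that contain $u^{2g}\C[u]$. Sending $A$ to $(A\cap u\C[u])/u^{2g}\C[u]$ identifies $T_g$ with a closed subvariety of $G_{2g-1}$, where $\C^{2g-1}$ has the basis $u,\dots,u^{2g-1}$. This is one of the territories of Ishii \cite{Is}; see \cite{Bo2} for a study of territories and of the action of coordinate changes on them. Each $A\in T_g$ defines a rational curve $C_A=\operatorname{Spec}A\cup\{\infty\}$ with one unibranch singular point. These curves form a family over $T_g$, and $H^1(C_A,\OO)=\C[u]/A$. We mark $\infty$ by means of the coordinate $1/u$.

The map $G_{2g-1}\to\BU(g)$ is $(2g-1)$-connected. Hence Theorem~\ref{th:irr} follows from Lemmas~\ref{l:core} and~\ref{l:terr} below.

\subsection{Weak homotopy equivalence $T_g\to|\I_g[1]|$}
Put $d=2g+1$. Let $Z$ be the stack of triples $(C,p,z)$, where $C\in\I_g$, $p$ is a smooth point, and $z$ is a local coordinate at $p$ given modulo $z^{d+2}$. It is a torsor over $\I_g[1]$ under a unipotent group, so it has the same homotopy type.

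The stack $Z$ is a separated algebraic space. Indeed, $\OO(dp)$ is very ample and has no $H^1$. The polar part and the constant term with respect to $z$ embed $H^0(\OO(dp))$ in $\C^{d+1}$, and in a family these spaces form a subbundle. An automorphism of a triple acts trivially on this subbundle, and hence on the curve. Now take two families over a discrete valuation ring and an isomorphism of their generic fibers. The two subbundles agree generically, so they are equal. Both families are then the closure of one generic fiber in one projective space, so the isomorphism extends. We may thus regard $Z$ as a Hausdorff complex analytic space.

The map $A\mapsto(C_A,\infty,1/u)$ from $T_g$ to $Z$ is injective, since an automorphism of $\PP^1$ is determined by its $2$-jet at a point. We identify $T_g$ with its image, a compact analytic subset. It is invariant under the action $t\cdot(C,p,z)=(C,p,z/t)$ of $\C^*$.

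\begin{lemma}\label{l:limits}
Let $x\in Z$. Then $t\cdot x$ converges to a point of $T_g$ as $t\to0$. If $t_i\cdot x$ converges in $Z$ for some sequence $t_i\to+\infty$, then $x\in T_g$.
\end{lemma}

\begin{proof}
The first statement is Pinkham's degeneration \cite[\S13]{Pi}. Lift $z$ to a formal coordinate. The ring $H^0(C\setminus p,\OO)\subset\C((z))$ has a basis $f_\gamma=z^{-\gamma}+\cdots$, indexed by a semigroup $\Gamma$ that omits exactly $g$ positive integers, all less than $2g$. The series $\tilde f_\gamma=t^\gamma f_\gamma(tz)$ form a $\C[t]$-basis of the Rees algebra of the filtration by pole order. It defines a flat family of irreducible curves over the $t$-line, completed by a smooth section at infinity. For large $\gamma$ this section has the local equation $\tilde f_\gamma/\tilde f_{\gamma+1}=z+\cdots$, so $z$ is a formal coordinate along it. The fiber over $t\neq0$ is $t\cdot x$. The fiber over $0$ is $C_A$, where $A$ is spanned by the $u^\gamma$ with $\gamma\in\Gamma$.

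Now suppose that $t_i\cdot x$ converges. Near the limit, the given jets extend to holomorphic coordinates that map onto a disc of fixed radius $\varepsilon$. So for large $i$ there are injective holomorphic maps $h_i$ from the disc $|\zeta|<\varepsilon t_i$ to the smooth locus $C^{\mathrm{sm}}$, with $h_i(0)=p$ and $z(h_i(\zeta))\equiv\zeta$ modulo $\zeta^{d+2}$.

Since $g>0$, the universal cover of $C^{\mathrm{sm}}$ is the disc or the plane. The $h_i$ lift to univalent functions with a common jet $a_1\zeta+\dots+a_{d+1}\zeta^{d+1}$. By the Koebe theorem the image of the $i$-th lift contains the disc of radius $|a_1|\varepsilon t_i/4$ about $0$, and the covering map is injective on this image. Hence $C^{\mathrm{sm}}\cong\C$. The coefficient bounds for univalent functions give $|a_k|\le c_k|a_1|(\varepsilon t_i)^{1-k}$ with constants $c_k$, so $a_k=0$ for $k\ge2$. Thus $z$ is the jet of a linear coordinate on $C^{\mathrm{sm}}$.

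It follows that the normalization of $C$ is $\PP^1$ with coordinate $u=1/z$, and that only $u=0$ lies over the singular locus. The algebra $A=H^0(C\setminus p,\OO)$ has codimension $g$ in $\C[u]$ and contains a power of the ideal $(u)$. The orders of vanishing of its elements form a semigroup with $g$ gaps, and such a semigroup contains all integers from $2g$ on. Therefore $A\supset u^{2g}\C[u]$, and $x\in T_g$.
\end{proof}

\begin{lemma}\label{l:core}
The inclusion $T_g\to Z$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
We follow the standard construction of a global attractor (see \cite{Ha}). Consider the flow $\phi_\tau(x)=e^{-\tau}\cdot x$, and let $U$ be a relatively compact open neighborhood of $T_g$. By Lemma~\ref{l:limits} every orbit eventually stays in $U$. By compactness there is $\tau_0$ such that each point of $\overline U$ is carried into $U$ at some time in $[1,\tau_0]$. So the compact set $B=\phi_{[0,\tau_0]}(\overline U)$ is invariant under the forward flow. Again by compactness, every compact subset of $Z$ is eventually carried into $B$.

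The compact sets $\phi_\tau(B)$ decrease. A point of their intersection has its backward orbit in $B$, and so lies in $T_g$ by Lemma~\ref{l:limits}. Therefore the flow carries every compact set into any given neighborhood of $T_g$. Since analytic pairs can be triangulated, some neighborhood deformation retracts onto $T_g$. The flow preserves $T_g$, so every map $(D^i,\partial D^i)\to(Z,T_g)$ is homotopic, as a map of pairs, to a map into $T_g$.
\end{proof}

\subsection{Connectivity of $T_g\to G_{2g-1}$}

\begin{lemma}\label{l:terr}
The inclusion $T_g\to G_{2g-1}$ is $g$-connected.
\end{lemma}

\begin{proof}
We verify the hypotheses of Lemma~\ref{l:cells} with $r=g$. Let $\Omega$ be a Schubert cell. Call the $g$ positions that are not pivots the \emph{gaps}. A point of $\Omega$ has the basis
\[
f_i=u^i+\sum_{j>i}a_{ij}u^j ,
\]
where $i$ runs over the pivots and $j$ over the gaps. It belongs to $T_g$ if and only if its span is closed under multiplication in $\C[u]/(u^{2g})$. Let $\mu$ be the smallest pivot and $F$ the largest gap. The span contains all $u^i$ with $i>F$.

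If $F<2\mu$, then $\Omega\subset T_g$. In this case $H^i_c(T_g\cap\Omega;L)$ vanishes below the real dimension of $\Omega$.

Suppose that $F\ge2\mu$. Consider the free entries $a_{\mu j}$ for all gaps $j>\mu$, and $a_{iF}$ for all pivots $i$ with $\mu<i<2\mu$. Let $e$ be their total number. There are $g+1-\mu$ entries of the first kind. Also, each of the $\mu-1$ integers strictly between $\mu$ and $2\mu$ accounts for one entry, and $a_{\mu F}$ is one more. So $e\ge g+1-\mu$ and $e\ge\mu$, whence $2e\ge g+1$. In particular $\Omega$ has real dimension greater than $g$.

We claim that $T_g\cap\Omega\cong\C^e\times Y$ for some possibly empty variety $Y$. The substitution
\[
u\longmapsto u\Bigl(1+\sum_{j>\mu}a_{\mu j}u^{j-\mu}\Bigr)^{1/\mu}
\]
is an automorphism of $\C[u]/(u^{2g})$. It preserves $T_g$ and $\Omega$, and takes $u^\mu$ to $f_\mu$. Hence $T_g\cap\Omega\cong\C^{g+1-\mu}\times T'$, where $T'$ is the part of $T_g\cap\Omega$ on which $f_\mu=u^\mu$.

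Next, membership in $T_g$ means that each product $f_if_{i'}$ lies in the span of the $f_l$ with $l\ge2\mu$. This span does not depend on the entries $a_{iF}$ with $\mu<i<2\mu$, and it contains all monomials of degree greater than $F$. Changing these entries alters the products only by such monomials. So the entries of the second kind are unconstrained on $T'$, which proves the claim.

Projecting to $Y$, we obtain $H^i_c(T_g\cap\Omega;L)=0$ for $i<2e$ and every local system $L$. Since $2e>g$, Lemma~\ref{l:cells} applies.
\end{proof}

This finishes the proof of Theorem~\ref{th:irr}.

\end{document}
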